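\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,mathrsfs,ntheorem}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Fin}{\mathscr{F}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\ov}{\mathfrak{o}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\qed}{\hfill$\Box$\medskip}
\newtheorem{main}{Theorem}
\newtheorem{question}[main]{Question}
\newtheorem{prop}[main]{Proposition}
\newtheorem{lemma}[main]{Lemma}
\newtheorem{cor}[main]{Corollary}
\theorembodyfont{\upshape}
\newtheorem{defi}[main]{Definition}

\title{Closed hyperbolic $2k$-manifold groups containing subgroups of type $\Fin_{k-1}$ not $\Fin_k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

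\begin{document}
\maketitle

\begin{abstract}
For all large $k$, every cocompact arithmetic lattice of the simplest type in ${\rm PO}(2k,1)$ virtually maps onto $\Z$ with kernel of type $\Fin_{k-1}$ but not of type $\Fin_k$. The degree $k-1$ is optimal. For every $k\ge2$ we obtain a kernel of type ${\rm FP}_{k-1}$ over the integers.
\end{abstract}

\section{Introduction}

This article is devoted to the following result.

\begin{main}\label{thm:main}
There is an integer $k_0$ with the following property. Let $k\ge k_0$ and let $\Gamma<{\rm PO}(2k,1)$ be any cocompact arithmetic lattice of the simplest type. Then some finite index subgroup $G<\Gamma$ has a surjective homomorphism $\phi\colon G\to\Z$ such that $\ker\phi$ is of type $\Fin_{k-1}$ and $H_k(\ker\phi,\Q)$ is infinite dimensional. Thus $\ker\phi$ is not of type $\Fin_k$.

For $2\le k<k_0$ the same holds with type ${\rm FP}_{k-1}$ (over $\Z$) in place of type $\Fin_{k-1}$.
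\end{main}

The groups $G$ are fundamental groups of closed real hyperbolic manifolds, and in each dimension they fall into infinitely many commensurability classes. We first review what was known.

Brady~\cite{brady} found a hyperbolic group with a subgroup of type $\Fin_2$ and not $\Fin_3$, and asked for examples in higher degrees. Llosa Isenrich, Martelli and Py~\cite{lmp} obtained hyperbolic groups mapping onto $\Z$ with a kernel of type $\Fin_3$ whose fourth homology group is infinitely generated. They Dehn filled one cusped hyperbolic $8$-manifold, due to Italiano, Martelli and Migliorini~\cite{imm}, whose finiteness properties are checked by computer. They also proposed lattices in ${\rm PO}(2k,1)$ as a source of examples for all $k$. Brady's question was then settled in all degrees by Llosa Isenrich and Py~\cite{lip}, using complex hyperbolic lattices and Lefschetz theory. Hyperbolic groups of every dimension $\ge3$ mapping onto $\Z$ with finitely presented kernel were recently found among subgroups of right-angled Coxeter groups~\cite{imn}.

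For real hyperbolic lattices of large dimension, the available results concern field coefficients. As observed in~\cite{lmp}, the theorems of Kielak~\cite{kielak} and Fisher~\cite{fisher} give kernels of type ${\rm FP}_{k-1}(\Q)$. The recent proof of the $\F_p$-Singer conjecture for these lattices~\cite{singer} allows one to replace $\Q$ by any field. This leaves the following problem.

\begin{question}\label{q}
Do lattices in ${\rm PO}(2k,1)$ virtually map onto $\Z$ with kernel of type $\Fin_{k-1}$?
\end{question}

Theorem~\ref{thm:main} answers it for large $k$, in the cocompact arithmetic case of the simplest type. Two obstacles separate it from the results over fields. Finiteness over all fields does not imply finiteness over $\Z$: the abelian group $\Z[t^{\pm1}]/(2-3t)$ is infinitely generated, but becomes finite dimensional over every field. And type ${\rm FP}_2$ does not imply finite presentability~\cite{bb}.

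We now outline the construction. From here on, $\Gamma<{\rm PO}(d,1)$ is a cocompact arithmetic lattice of the simplest type. A \emph{wall class} is a real linear combination of classes dual to embedded totally geodesic hypersurfaces in a finite cover, see Section~\ref{sec:walls}. We first find a wall class whose ``kernel is finitely presented'', in the sense of the BNSR invariant $\Sigma^2$.

\begin{main}\label{thm:fp}
There is $d_0$ such that for $d\ge d_0$ some finite index subgroup $G<\Gamma$ has a wall class $\psi$ with $\pm\psi\in\Sigma^2(G)$.
\end{main}

The class has independent Gaussian coefficients. We show that triangles can be pushed towards infinity so that the associated height function increases. We then perturb the class, in deeper covers, to gain the homological finiteness properties.

\begin{main}\label{thm:int}
Let $d\ge4$ and $n=\lfloor d/2\rfloor-1$. Some finite index subgroup of $\Gamma$ maps onto $\Z$ with kernel of type ${\rm FP}_n$. If some finite index subgroup $G<\Gamma$ has a wall class $\psi$ with $\pm\psi\in\Sigma^2(G)$, then the kernel can also be taken finitely presented.
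\end{main}

The proof interpolates between the coefficient fields $\Q$ and $\F_p$ by a segment of valuations. Bieri and Groves~\cite{bg} used such valuations for metabelian groups. We extend Kielak's argument~\cite{kielak} to them, and handle the degenerate points of the segment by cutting along a hypersurface. We rely here on the main theorem of~\cite{singer}, which is a recent preprint and itself uses a preprint of Goel on values of $L$-functions. Theorem~\ref{thm:fp} does not depend on it.

The last ingredient is the closed case of~\cite[Theorem 5]{lmp}. It shows that the degree in Theorem~\ref{thm:main} cannot be improved.

\begin{prop}\label{prop:mid}
Let $G$ be the fundamental group of a closed orientable hyperbolic $2k$-manifold and let $\phi\colon G\to\Z$ be onto. If $\ker\phi$ is of type ${\rm FP}_{k-1}$, then $H_k(\ker\phi,\Q)$ is infinite dimensional.
\end{prop}

A finitely presented group of type ${\rm FP}_n$ is of type $\Fin_n$~\cite[VIII.7]{brown}. So Theorem~\ref{thm:main} follows from Theorems~\ref{thm:fp} and~\ref{thm:int} and Proposition~\ref{prop:mid}, applied in an orientable cover.

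Two things remain open. Our $k_0$ is very large, and for $3\le k<k_0$ we do not prove finite presentability. In large odd dimension $2k+1$ we also get kernels of type $\Fin_{k-1}$, which is one degree short of what virtual fibering over the circle would require.

\section{Walls and finiteness properties}

This section collects the background we need and proves Proposition~\ref{prop:mid}.

\subsection{BNSR invariants}

Let $M=\Hy^d/G$ be a closed hyperbolic manifold and let $\psi\in H^1(G,\R)$ be nonzero. A \emph{height function} for $\psi$, on a set with a $G$-action, is a function satisfying $f(gx)=f(x)+\psi(g)$. On $\Hy^d$ we ask that it be locally bounded. Let $C$ be the cellular chain complex of $\Hy^d$ for a $G$-invariant cell structure, and choose a height function on the cells. The \emph{Novikov complex} $\widehat C$ consists of the formal integer sums of cells with finitely many terms below any given height.

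The invariants $\Sigma^2(G)$ and $\Sigma^n(G,\Z)$ are open cones in $H^1(G,\R)\setminus\{0\}$. Membership in them is preserved by restriction to finite index subgroups. We use the following facts, see~\cite{br,renz} and~\cite[\S5]{fisher}.
\begin{enumerate}
\item For rational $\psi$, the kernel is finitely presented if and only if $\pm\psi\in\Sigma^2(G)$. It is of type ${\rm FP}_n$ if and only if $\pm\psi\in\Sigma^n(G,\Z)$.
\item We have $\psi\in\Sigma^2(G)$ if there is $c$ such that every map from $S^0$ or $S^1$ to $\{f\ge0\}\subset\Hy^d$ is null-homotopic in $\{f\ge-c\}$.
\item We have $\psi\in\Sigma^n(G,\Z)$ if and only if $H_i(\widehat C)=0$ for $i\le n$.
\end{enumerate}

\noindent{\it Proof of Proposition~\ref{prop:mid}.} The rank $r_i$ of the $\Q[t^{\pm1}]$-module $H_i(\ker\phi,\Q)$ is the dimension of $H_i(M,\Q(t))$. By hypothesis $r_i=0$ for $i<k$. By Poincar\'e duality $r_i=0$ for $i>k$. Hence $r_k=|\chi(M)|\neq0$.\qed

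\subsection{Wall classes}\label{sec:walls}

After passing to a finite index subgroup, $\Gamma$ is torsion-free and consists of integral automorphisms of a quadratic form $\langle\,,\rangle$ over a totally real field $F$. The form has signature $(d,1)$ at the identity embedding and is definite at the others. A hyperplane of $\Hy^d$ is \emph{rational} if it has a normal vector in $F^{d+1}$. Rational hyperplanes are dense. The stabilizer of a nonempty intersection of them acts cocompactly on it, and in dimension $\ge2$ it does so as an arithmetic lattice of the simplest type.

A \emph{wall system} $\Hs$ is a finite union of $\Gamma$-orbits of rational hyperplanes. A finite index subgroup $G<\Gamma$ is \emph{clean} if these hyperplanes project to embedded two-sided hypersurfaces in $\Hy^d/G$, called \emph{walls}. A co-oriented wall $S$ has a dual class $\chi_S\in H^1(G,\Z)$. The real span of these classes is the space $\W(G)$ of \emph{wall classes}. Wall classes remain wall classes when we shrink $G$ or enlarge $\Hs$.

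For a clean subgroup $G_0$, define inductively
\[
K_j=\bigcap_S\ker\chi_S,\qquad G_{j+1}=\bigcap_S\chi_S^{-1}(2\Z),
\]
where $S$ runs over the walls of $\Hy^d/G_j$. These subgroups are normal in $G_0$, and $K_{j+1}<K_j<G_{j+1}$. The group $G_j/K_j$ is free abelian of finite rank, and $\W(G_j)={\rm Hom}(G_j/K_j,\R)$. The next lemma is a form of Agol's RFRS property~\cite{agol08}.

\begin{lemma}\label{lem:rfrs}
Every wall system is contained in one with the following properties. Its complementary regions are bounded, and there is a clean bi-orderable subgroup $G<\Gamma$ such that $\bigcap_jG_j=\{1\}$ for every finite index subgroup $G_0<G$.
\end{lemma}

\pf Add orbits until the regions are bounded. Then $\Gamma$ acts properly and cocompactly on the dual ${\rm CAT}(0)$ cube complex $X$, and $X/G$ is special for some finite index subgroup $G$~\cite{bhw,agol13}. So $G$ is clean. It embeds in a right-angled Artin group~\cite{hw}, hence is bi-orderable. Moreover, for each $j$, a combinatorial geodesic in $X$ spells a reduced word in the right-angled Artin group whose generators are the walls of $\Hy^d/G_j$, with commutation corresponding to intersection.

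Let $1\neq g\in G_j$ and let $H_1,\dots,H_r$ be the hyperplanes crossed by a geodesic from a vertex $x$ to $gx$. If they lie in distinct $G_j$-orbits, then $g\notin G_{j+1}$. Otherwise choose $a<b$ with $H_a$ and $H_b$ above the same wall $S$ and with $b-a$ minimal. Let $\gamma\in G_j$ satisfy $\gamma H_a=H_b$. We compute the numbers $\chi_{S'}(\gamma)$ by following the geodesic from $H_a$ to $H_b$ and then moving along $H_b$.

If the two crossings of $S$ have the same sign, then $\chi_S(\gamma)$ is odd. If not, since the word is reduced, a wall $S'$ disjoint from $S$ is crossed between them. By minimality it is crossed once, so $\chi_{S'}(\gamma)$ is odd. In both cases $\gamma\notin G_{j+1}$. Thus the number of pairs of the $H_i$ lying in one orbit drops at each stage, and $g$ eventually leaves the chain.\qed

\subsection{Homology with coefficients in division rings}

Let $G$ be a bi-ordered group and $\F$ a field. The formal sums over $G$ with well-ordered support form the Malcev--Neumann division ring $\F((G))$. For $L<G$, the division subring generated by $\F L$ is the Hughes-free division ring $\mathcal D_{\F L}$, which is used to define $\ell^2$-Betti numbers over $\F$~\cite{jz,fisher}. We use the following case of the main theorem of~\cite{singer}.

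\begin{main}\label{thm:singer}
Let $d\ge3$ be odd and let $L<{\rm PO}(d,1)$ be a RFRS cocompact arithmetic lattice of the simplest type. Then $H_*(L,\mathcal D_{\F L})=0$ for every field $\F$.
\end{main}

The even dimensions follow by an argument of Davis and Okun~\cite{do}.

\begin{cor}\label{cor:singer}
Let $G$ be a finite index subgroup of the group in Lemma~\ref{lem:rfrs}. Let $Y$ be $M=\Hy^d/G$ or a component of an intersection of walls. Then $H_i(Y,\F((G)))=0$ for $i<\frac12\dim Y$.
\end{cor}

\pf We use induction on $e=\dim Y$. The cases $e\le1$ are clear, and Theorem~\ref{thm:singer} covers odd $e\ge3$. Let $e$ be even. The walls not containing $Y$ meet it in hypersurfaces. Let $Z$ be their union. Then $Y$ is obtained from $Z$ by attaching $e$-cells. An intersection of $r+1$ of these hypersurfaces has dimension at least $e-r-1$. By induction and the Mayer--Vietoris spectral sequence, the homology of $Z$ vanishes in degrees below $\min_r\big(r+\frac{e-r-1}2\big)=\frac{e-1}2$. So does that of $Y$.\qed

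\section{Finitely presented kernels}

Here we prove Theorem~\ref{thm:fp}. Choosing a height function by putting signs on walls goes back to~\cite{jnw}. We put $m=d-1$, $N=m^3$ and $J=\lfloor m/3\rfloor$, and assume that $m$ is large. We fix disjoint subsets $B_0,B_1,B_2\subset\{1,\dots,m\}$ of size $J$.

\subsection{Random wall classes}

We work in the upper half-space $\R^m\times(0,\infty)$. A hyperplane $H$ is a hemisphere with centre $c$ and radius $r$, or is vertical ($r=\infty$). Let $\one_H$ be equal to $1$ inside $H$, to $0$ outside and to $\frac12$ on $H$. For vertical $H$ we choose an inside arbitrarily. The isometry invariant measure on hyperplanes is
\[
d\nu=\frac{dc\,dr}{{\rm vol}(B^m)\,r^{m+1}}.
\]
By Crofton's formula, the hyperplanes separating $x$ from $x'$ have measure $d(x,x')$.

In the hyperboloid model, let $n_H$ be the inward unit normal of $H$. The side of $H$ containing $x$ is given by the sign of $\langle n_H,x\rangle$. Also $1/r=|\langle n_H,v_\infty\rangle|$ for a suitable isotropic vector $v_\infty$.

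\begin{lemma}\label{lem:equi}
There are a wall system $\Hs$, consisting of one $\Gamma$-orbit, and $\mu>0$ such that
\[
|\mu\cdot\#(\Hs\cap gA)-\nu(A)|\le1/N
\]
for every isometry $g$ and every set $A$ of hemispheres with $1\le r\le N$ and $|c|\le2N$ that is defined by at most ten affine inequalities on $n_H$.
\end{lemma}

\pf Take distinct orbits $\Hs_i$ of rational hyperplanes. By Mozes and Shah~\cite{ms}, the corresponding closed hypersurfaces equidistribute in the frame bundle of $\Hy^d/\Gamma$. Equivalently, suitable multiples $\nu_i$ of the counting measures on $\Hs_i$ converge weakly to $\nu$.

Suppose that each $\nu_i$ violates the inequality for some $g_i$ and $A_i$. By cocompactness we may assume that $g_i$ converges, and then $g_i^{-1}\nu_i\to\nu$. We may also assume that the normalized inequalities defining $A_i$ converge. Since $\nu$ gives measure zero to the normals lying in any affine hyperplane, $\nu_i(g_iA_i)-\nu(A_i)\to0$. This is a contradiction.\qed

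\begin{lemma}\label{lem:cover}
There is $C_1$ such that for every $R\ge1$, $\Gamma$ has a clean normal subgroup $\Gamma_R$ of index at most $e^{C_1R}$ with the following property. The hyperplanes of $\Hs$ meeting any given ball of radius $R$ lie in distinct $\Gamma_R$-orbits.
\end{lemma}

\pf By cocompactness it suffices to consider one ball, at the cost of increasing $R$ by a constant. The hyperplanes of $\Hs$ have integral normal vectors $\pm\gamma n_0$, with $\gamma\in\Gamma$. For those meeting the ball, all Galois conjugates of all coordinates are $O(e^R)$. So these vectors are pairwise incongruent modulo some integer of size $O(e^R)$. Take the principal congruence subgroup of that level. It preserves co-orientations, and it is clean because crossing hyperplanes lie in distinct orbits.\qed

Given $R$, let $\psi=\sum a_S\chi_S\in\W(\Gamma_R)$, where the $a_S$ are independent centred Gaussian variables of variance $\mu$. This class has a height function $f$ with
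\begin{equation}\label{eq:f}
f(x)-f(x')=\sum_{H\in\Hs}a_H\big(\one_H(x)-\one_H(x')\big),
\end{equation}
where $a_H=\pm a_S$ if $H$ lies above $S$. The $a_H$ with $H$ meeting a given ball of radius $R$ are independent. We shall take $R=T\log N+R_0$, where the integer $T$ tends to infinity and $R_0$ does not depend on $T$.

\subsection{Pushing one triangle}

Put $y_t=N^{-t}$. \emph{Layer $t$} consists of the hyperplanes of $\Hs$ with radius in $[y_t,y_{t-1})$. Let $h_t=\sum a_H\one_H$, summed over layer $t$.

We consider simplicial $2$-complexes that are mapped affinely on simplices to $\R^m$, and whose vertices are coloured by $0,1,2$ with adjacent colours distinct. Subdivide each triangle in the standard way into $Q^2$ triangles, and give the vertex with barycentric coordinates $(a_0,a_1,a_2)/Q$ the colour $a_1+2a_2$ modulo $3$. This produces another such complex.

\emph{Step $t$} applies to a complex whose triangles have diameter at most $y_t/N$. At a vertex $z$ of colour $i$ we compute
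\[
Y_j=h_t(z+y_te_j,y_t)-h_t(z-y_te_j,y_t)\qquad(j\in B_i).
\]
We move $z$ by $y_tu(z)$, where $u(z)=J^{-1/2}\sum_{j\in B_i}{\rm sign}(Y_j)e_j$ and ${\rm sign}(0)=1$. We then subdivide with $Q=2N^2$. The new triangles have diameter at most $y_{t+1}/N$.

Start with a triangle of diameter at most $N^{-2}$, perform Steps $1,\dots,T$, and place the result at height $y_T$. The triangle \emph{fails} if $\sum_{t=1}^Th_t(P)\le T$ for some final vertex $P$. All hyperplanes involved meet a ball of radius $T\log N+O(1)$, so their weights are independent.

\begin{prop}\label{prop:one}
If $m$ is large enough, the triangle fails with probability at most $e^{-T}$.
\end{prop}

\pf In this proof all implied constants are absolute. Fix combinatorially a final vertex $P$ and a sequence of triangles $\tau_1,\dots,\tau_T$ from which it descends, where $\tau_t$ is present at the start of Step $t$. Let $Y^t\in\R^{3J}$ collect the numbers $Y_j$ computed at the three vertices of $\tau_t$.

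The position of $\tau_t$ depends only on $Y^1,\dots,Y^{t-1}$. Given these, $Y^t$ is a linear function of the weights in layer $t$. The point $P$ depends only on $Y^1,\dots,Y^T$. Hence, conditionally on $Y^1,\dots,Y^T$, the variables $h_t(P)$ are independent and Gaussian. The law of $h_t(P)$ is that obtained by treating $P$ and $\tau_t$ as fixed and conditioning on $Y^t$.

To compute this law, apply a similarity so that $y_t=1$ and the vertices $z_0,z_1,z_2$ of $\tau_t$ satisfy $z_0=0$ and $|z_i|\le1/N$. Write $Y=Y^t$ and $P=(p,y)$, so that $y\le1$. The later displacements add up to at most $2/N$. Therefore
\[
|p-u|\le3/N,\qquad\text{where }u=\sum_i\alpha_iu(z_i),\quad\alpha_i\ge0,\quad\sum_i\alpha_i=1.
\]
The hemispheres of radius in $[1,N)$ whose base contains $p$ have measure $\log N$. By Lemma~\ref{lem:equi}, the variance of $h_t(P)$ is at most $2\log N$, and conditioning does not increase it.

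Let $x_j^\pm=(\pm e_j,1)$. In the covariances ${\rm Cov}(Y_j,Y_l)$ and ${\rm Cov}(h_t(P),Y_j)$ we make three replacements.
\begin{itemize}
\item We replace the weighted count of hyperplanes by $\nu$. This costs $O(1/N)$ by Lemma~\ref{lem:equi}.
\item We replace $z_i$ by $0$. This costs $O(1/N)$ by Crofton's formula.
\item We replace the layer by the set of all hyperplanes. No hyperplane of radius $<1$ separates $x_j^+$ from $x_j^-$, and those of radius $\ge N$ that do have measure at most $\int_N^\infty4m\,r^{-2}dr=4m/N$.
\end{itemize}
The resulting integrals are computed by Crofton's formula and the reflection symmetries. Up to errors $O(m^{-2})$ we get
\[
{\rm Cov}(Y_j,Y_l)=\varrho\,\delta_{jl},\qquad{\rm Cov}(h_t(P),Y_j)=\beta_j:=\tfrac12\big(d(P,x_j^-)-d(P,x_j^+)\big),
\]
where $\varrho=d(x_j^+,x_j^-)={\rm arccosh}\,3\in(1,2)$.

Now $2y\cosh d(P,x_j^\pm)=|p|^2+2+y^2\mp2p_j$. For large $m$ these two numbers lie in $[\frac32+y^2,5]$. On that interval the derivative of $A\mapsto{\rm arccosh}(A/2y)$ is $(A^2-4y^2)^{-1/2}\in[\frac15,1]$. So $\beta_j=b_jp_j$ with $\frac25\le b_j\le2$.

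The covariance matrix of $Y$ is $\varrho I+O(1/m)$ in operator norm. Hence the conditional mean of $h_t(P)$ is $\varrho^{-1}\sum_jb_ju_jY_j+O(\|Y\|_2/m)$. For $j\in B_i$ we have $u_jY_j=\alpha_iJ^{-1/2}|Y_j|$. The conditional mean is thus at least
\[
g(Y):=\frac1{5\sqrt J}\min_i\sum_{j\in B_i}|Y_j|-C\frac{\|Y\|_2}m,
\]
with $C$ absolute.

Given $Y^1,\dots,Y^{t-1}$, the vector $(Y_j)_{j\in B_i}$ has density at most $(2\pi)^{-J/2}$. The $\ell^1$-ball of radius $J/10$ has volume at most $(e/5)^J$. So $\sum_{j\in B_i}|Y_j|\le J/10$ has probability at most $e^{-J}$. Also $\mathbb E\,e^{2C\|Y\|_2/m}=O(1)$. By the Cauchy--Schwarz inequality, $\mathbb E\,e^{-g(Y)}\le e^{-c\sqrt m}$ for an absolute $c>0$ and large $m$. Therefore
\[
\mathbb E\exp\Big(-\sum_th_t(P)\Big)\le\big(Ne^{-c\sqrt m}\big)^T.
\]
There are at most $3(2N^2)^{2T}$ final vertices. By Markov's inequality, the failure probability is at most $3(4eN^5e^{-c\sqrt m})^T$. Since $N=m^3$, this is at most $e^{-T}$ for large $m$.\qed

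\subsection{Pushing all triangles}

We now fix $m$. Let $\mathcal S_b$ be the horosphere at height $N^{-Tb}$, for $b\in\Z$.

\begin{prop}\label{prop:all}
For a suitable $R_0$ and $T\to\infty$, the following holds with probability tending to $1$. There is $C$ such that for every $b$, every compact polyhedron $Z$ of dimension at most $2$ and every map $k\colon Z\to\mathcal S_b$, there is a map $k'\colon Z\to\mathcal S_{b+1}$ with $d(k,k')\le C$ and $f\circ k'\ge f\circ k+1$.
\end{prop}

\pf Let $\mathcal T$ be the barycentric subdivision of the $2$-skeleton of the unit cubical grid in $\R^m$, coloured by dimension. Each of its triangles meets at most $\Delta=\Delta(m)$ others. Let $r$ be an integer, to be chosen below, and put $s=12\Delta r$.

For each colour $i$ choose distinct unit vectors $\omega_{i,1},\dots,\omega_{i,s}\in\R^{B_i}$. A \emph{label} is a triple $(a_0,a_1,a_2)\in\{1,\dots,s\}^3$. Two labels are \emph{disjoint} if they differ in every coordinate. In that case the triangles with vertices $\omega_{i,a_i}$ are disjoint.

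Given a triangle of $\mathcal T$ and a label, move the vertex of colour $i$ by $\Lambda\omega_{i,a_i}$. Here $\Lambda$ is so large that disjoint labels give triangles at distance more than $5$. Then subdivide into $Q_0^2$ triangles of diameter at most $N^{-2}$. The label \emph{fails} if one of these small triangles does. The constants $\Lambda$ and $Q_0$ do not depend on $T$, and we take $R_0$ large in terms of $\Lambda$. Since the layers $t\ge1$ have radii less than $1$, disjoint labels involve disjoint sets of hyperplanes. Their failures are therefore independent.

Call a triangle of $\mathcal T$ \emph{bad} if more than $s^3/4\Delta$ labels fail. Each label shares a coordinate with at most $3s^2$ labels, so a bad triangle has $r$ pairwise disjoint failing labels. By Proposition~\ref{prop:one}, a triangle is bad with probability at most $C_re^{-rT}$. Here and below $C_r$ denotes constants independent of $T$.

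The same estimate holds for the image of the whole construction under any isometry $g$. We claim that, as $g$ and the triangle vary, there are at most $C_re^{C_2T}$ distinct events ``the triangle is bad'', with $C_2$ independent of $r$. There are finitely many triangles up to translation. The event is unchanged when $g$ is multiplied on the left by an element of $\Gamma_R$. So we may let $g$ range over $[\Gamma:\Gamma_R]$ translates of a fixed compact set.

Fix one translate. Over all labels and all possible values of the signs of the $Y_j$, the construction uses at most $C_re^{O(T)}$ points $x$ and hyperplanes $H$. The event is determined by the signs of the numbers $\langle gx,n_H\rangle$, $\langle gv_\infty,n_H\rangle$ and $\langle gv_\infty,n_H\rangle\pm1/y_t$. These are affine functions of the $(d+1)^2$ entries of $g$. As $\ell$ affine functions on $\R^D$ have at most $(2\ell+1)^D$ sign patterns, the claim follows from Lemma~\ref{lem:cover}.

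Choose $r>C_2$. With probability tending to $1$, no triangle is bad for any $g$. Since there are at most $e^{C_1R}$ walls, we also have $|a_S|\le T^{2/3}$ for all $S$ with probability tending to $1$. Assume that both properties hold. After a dilation we may take $b=0$.

By cellular approximation, we can move $k$ by a distance at most $\sqrt m$ into a finite subcomplex of $\mathcal T$. This changes $f\circ k$ by $O(T^{2/3})$. Give each vertex of the subcomplex a uniformly random index in $\{1,\dots,s\}$. Each triangle receives a failing label with probability at most $1/4\Delta$. By the Lov\'asz local lemma~\cite{as}, some choice of indices gives no failing label. Make the corresponding displacements and subdivision, and perform Steps $1,\dots,T$. These operations agree on shared faces, so they define a continuous map from the subcomplex to $\mathcal S_1$ with bounded displacement. Composing with it gives $k'$.

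Let $x\in\mathcal S_0$ lie in a triangle of the subcomplex, and let $P$ be a final vertex coming from that triangle. In~\eqref{eq:f} for $f(P)-f(x)$, the hyperplanes of radius less than $1$ contribute $\sum_{t\le T}h_t(P)>T$. Any other contributing hyperplane meets $\mathcal S_0$ within a distance of $x$ that is bounded independently of $T$. So these contribute $O(T^{2/3})$. Every point of the image is within distance $1$ of a final vertex of its triangle. Thus $f\circ k'\ge f\circ k+T-O(T^{2/3})$.\qed

\noindent{\it Proof of Theorem~\ref{thm:fp}.} The functions $f$ and $-f$ have the same law. So we can fix $T$ and $\psi$ such that Proposition~\ref{prop:all} holds for both. In particular $\psi\ne0$. We check that $\psi\in\Sigma^2(\Gamma_R)$. The argument for $-\psi$ is the same.

Let $Z$ be an interval or a disc, and let $g\colon Z\to\Hy^d$ satisfy $f\circ g\ge0$ on $\partial Z$. Write the Euclidean height of $g(z)$ as $N^{-T\ell(z)}$. Choose an integer $b_0\le\min\ell$ and put $g_{b_0}=g$. Given $g_b$, project it vertically to $\mathcal S_b$ and apply Proposition~\ref{prop:all} to get $k'\colon Z\to\mathcal S_{b+1}$. Put $g_{b+1}=k'$ where $\ell\le b$, and $g_{b+1}=g$ where $\ell\ge b+1$. In between, interpolate along geodesics.

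For each $z$, the point $g_b(z)$ first stays fixed. It then makes at most two moves of uniformly bounded length. After that, each move has bounded length and increases $f$ by at least $1$. So $f\circ g_b\ge0$ on $Z$ for large $b$. Moreover the geodesic homotopies between consecutive maps keep $\partial Z$ in $\{f\ge-c\}$, with $c$ independent of $g$. Hence $g|_{\partial Z}$ is null-homotopic in $\{f\ge-c\}$.\qed

\section{Valued division rings and Novikov rings}

Kielak~\cite[\S5]{kielak} showed that elements of the Linnell division ring of a RFRS group can be expanded in Novikov rings of finite index subgroups. In this section we adapt his induction so that it uses only wall classes and keeps track of divisibility by a prime. Throughout, $G=G_0$ is a finite index subgroup of the group in Lemma~\ref{lem:rfrs}, with a fixed bi-order.

\subsection{The division rings}

We treat two cases together.
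\begin{itemize}
\item \emph{Case $\varpi=0$.} Here $\ov=\Q$, $\mathfrak E=\Q((G))$, and $v$ is the trivial valuation.
\item \emph{Case $\varpi=p$.} Here $\ov=\Z_{(p)}$ and $\mathfrak E=\big(\varprojlim_M(\Z/p^M)((G))\big)[1/p]$. Its elements are series with $p$-adic coefficients, and $v(x)$ is the least valuation of a coefficient of $x$. Since $\F_p((G))$ is a division ring, so is $\mathfrak E$, and $v$ is a valuation on it.
\end{itemize}
For $L<G$ let $D_L$ be the division subring of $\mathfrak E$ generated by $\Q L$. Its elements are supported on $L$. Let $\Or_L=\{x\in D_L:v(x)\ge0\}$. This is a local ring with maximal ideal $\varpi\Or_L$.

Suppose that $L'$ is normal in $L$ and that $A=L/L'$ is free abelian of finite rank. Distinct cosets have disjoint supports. So $D_{L'}$ and $L$ generate a crossed product $D_{L'}*A$, consisting of finite sums $\sum x_tt$ over coset representatives, and $v(\sum x_tt)=\min v(x_t)$. This ring is a Noetherian domain, and $D_L$ is its ring of fractions. Hence $\Or_L$ is the Ore localization of $\Or_{L'}*A$ at the elements of valuation $0$.

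For a chain complex and maps $h_i$ from degree $i$ to degree $i+1$, with $0\le i\le n$, we write $[h]=\partial h+h\partial$. This is defined in degrees $\le n$. A free complex is exact in those degrees if and only if $[h]=1$ for some $h$.

\begin{lemma}\label{lem:nak}
Let $\varpi=p$. If a finite free complex over $\Z L$ is exact in degrees $\le n$ over $\F_p((G))$, then it is so over $\Or_L$ and over $D_L$.
\end{lemma}

\pf It is exact in these degrees over the division subring $\Or_L/p\subset\F_p((G))$. Lift a contraction to get $h$ with $[h]\equiv1$ modulo $p$. Then $[h]$ is invertible, commutes with $\partial$, and sends cycles to boundaries.\qed

\subsection{Expansions}

Let $G'<G$ have finite index, let $f\colon G\to\R$ be a height function for a character of $G'$, and let $R$ be a commutative ring. Let $\Lambda_f(R)$ be the ring of matrices $c\colon G\times G\to R$ that are invariant under left translation by $G'$ and have the following property. For each $y$ and $r$, only finitely many $g$ with $f(g)\le r$ satisfy $c(y,g)\neq0$. This is the ring of $[G:G']\times[G:G']$ matrices over the Novikov ring of $G'$. It contains $RG$, acting by right multiplication.

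\begin{prop}\label{prop:exp}
Let $\psi\in\W(G)$ have kernel $K_0$. Let $X\subset\Or_G$ be finite and let $M\ge1$. There are a finite index subgroup $G'<G$, a class in $\W(G')$ with height function $f'\colon G\to\R$, and a constant $C$, such that the following holds for all small $\varepsilon>0$ and for $f=\pm(\psi+\varepsilon f')$.
\begin{enumerate}
\item The natural map $\Z G\to\Lambda_f(\ov/\varpi^M)$ extends to a ring homomorphism $\rho$ on the subring generated by $G$ and $X$.
\item If $x\in X\cap\Or_{K_0}$ and $\rho(x)(y,g)\ne0$, then $y^{-1}g\in K_0$ and $f(g)-f(y)\ge-C\varepsilon$.
\end{enumerate}
One can use the same $G'$ and $f'$ for finitely many triples $(\varpi,M,X)$.
\end{prop}

We first set up the expansions. Put $L_0=G$ and $L_{j+1}=K_j$, so that $L_j<G_j$. Put $A_j=L_j/L_{j+1}$ and $R_j=\Or_{L_j}/\varpi^M$. Let $\psi_0=\psi$. For $j\ge1$ choose $\psi_j\in\W(G_j)$ with kernel $K_j$. Let $f_j\colon G\to\R$ be a height function for $\psi_j$, with $f_0=\psi$. For $y\in G$ and $t\in L_j$ set
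\[
\theta_{j,y}(t)=f_j(yt)-f_j(y)=\psi_j(yty^{-1}).
\]
This is an injective character of $A_j$, and it depends only on the coset $G_jy$.

Let $\theta$ be one of these characters. Consider the ring of series $\sum x_tt$ over $A_j$, with $x_t\in R_{j+1}$, that have finitely many terms below any given value of $\theta$. A series that is nonzero modulo $\varpi$ is invertible in this ring. So the Ore localization $R_j$ maps homomorphically to it. We call the image of $x\in R_j$ its \emph{$\theta$-expansion}.

Fix $n\ge j$. For $y\in G$ and $x\in R_j$ we define a formal sum $y*x$ by downward induction on $j$. If $j=n$, then $y*x=yx$. If $j<n$, then
\[
y*x=\sum_t(y*x_t)\,t,\qquad\text{where $\textstyle\sum x_tt$ is the $\theta_{j,y}$-expansion of }x.
\]
Thus $y*x$ has one term in $gR_n$ for each coset $gL_n\subset yL_j$. The construction commutes with left translation by $G_n$. By uniqueness of the expansions, it also satisfies
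\begin{equation}\label{eq:conj}
y*(gxg^{-1})=\big((yg)*x\big)g^{-1}\qquad(g\in G).
\end{equation}

For positive numbers $\lambda=(\lambda_j,\dots,\lambda_{n-1})$ put $f_\lambda=\sum\lambda_if_i$. A statement holds \emph{for steep $\lambda$} if it holds when $\lambda_{n-1}$ is large, $\lambda_{n-2}$ is large in terms of $\lambda_{n-1}$, and so on. Finitely many such statements hold simultaneously for steep $\lambda$. Let $|\cdot|$ be a word length on $G$. Note that $|f_i(yg)-f_i(y)|=O(|g|)$ uniformly in $y$.

\begin{defi}
An element $x\in R_j$ is \emph{$n$-tame} on a coset $Y=G_jy_0$ if the following hold.
\begin{enumerate}
\item[(a)] For $y\in Y$, each term of $y*x$ lies in the group ring. We then write $y*x=\sum_gc_x(y,g)g$ with $c_x(y,g)\in\ov/\varpi^M$.
\item[(b)] For steep $\lambda$ there is $C$ such that, whenever $y\in Y$ and $c_x(y,g)\ne0$,
\[
f_\lambda(g)-f_\lambda(y)\ge|y^{-1}g|-C.
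\]
\end{enumerate}
It is \emph{tame} if it is $n$-tame for some $n$. Tameness on a union of cosets means tameness on each of them.
\end{defi}

An $n$-tame element is $(n+1)$-tame, with the same $c_x$. Indeed, rescaling the old coordinates of $\lambda$ absorbs the new term $\lambda_nf_n$. If $x$ is $n$-tame on $Y$, then so are the coefficients $x_t$ of its $\theta_{j,y_0}$-expansion, because $f_j$ is constant on cosets of $L_{j+1}$. Conversely, a finite sum $\sum x_tt$ with $n$-tame coefficients is $n$-tame.

The elements that are $n$-tame on $Y$ form a ring, and
\begin{equation}\label{eq:mult}
c_{xx'}(y,g)=\sum_zc_x(y,z)\,c_{x'}(z,g).
\end{equation}
The sum is finite by (b). We prove this by downward induction on $j$, the case $j=n$ being clear. Each coefficient of the expansion of $xx'$ is a finite sum coming from the products $x_t(tx'_{t'}t^{-1})tt'$. Apply the induction hypothesis and~\eqref{eq:conj}, noting that $\theta_{j,z}=\theta_{j,y}$ for $z\in yL_j$. This gives (a) and~\eqref{eq:mult}. Then (b) follows, with the two constants adding.

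\begin{lemma}\label{lem:inv}
If a unit $x\in R_j$ is tame on $Y$, then so is $x^{-1}$.
\end{lemma}

\pf Let $\theta=\theta_{j,y_0}$. Among the coefficients $x_t$ of $x$ that are units, let $x_{t_0}$ be the one with $\theta(t_0)$ least. We claim that if $x_{t_0}^{-1}$ is tame on $Y$, then so is $x^{-1}$.

Write $(x_{t_0}t_0)^{-1}x=1-a-b$. Here $b$ is a finite sum with coefficients divisible by $\varpi$, and all terms of $a$ have $\theta\ge\delta$ for some $\delta>0$. Both $a$ and $b$ are $n$-tame for some $n>j$. By increasing $\lambda_j$, we see that $a$ satisfies (b) with $C=0$ for steep $\lambda$. The expansion of $(1-a-b)^{-1}$ is the sum of all words in $a$ and $b$. Words containing $b$ at least $M$ times vanish. So each coefficient receives finitely many contributions, and by~\eqref{eq:mult} all words satisfy (b) with a single constant. This proves the claim.

If $x$ is $n$-tame, so is $x_{t_0}\in R_{j+1}$. Applying the claim repeatedly, we reduce to the case where $x$ lies in the group ring. There we use induction on the size of the support, the case of one element being clear. After multiplying by a group element, we may assume that the support contains $1$. By Lemma~\ref{lem:rfrs} it lies in some $L_i$ but not in $L_{i+1}$. At level $i$ each coefficient of $x$ has smaller support. The claim, applied on each coset of $G_i$, completes the induction.\qed

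\noindent{\it Proof of Proposition~\ref{prop:exp}.} Let $\Or'\subset\Or_G$ consist of the elements that are tame on $G$ modulo $\varpi^M$ for every $M$. This is a subring containing $\ov G$. By Lemma~\ref{lem:inv} it contains the inverse of each of its elements of valuation $0$. If $\varpi=p$, $x\in\Or_G$ and $px\in\Or'$, then $x\in\Or'$. Indeed, the expansions of $x$ modulo $p^M$ are those of $px$ modulo $p^{M+1}$, divided by $p$. So $\Q\Or'$ is a division ring containing $\Q G$, and $\Or'=\Or_G$.

The same applies to the sequence $(-\psi_j)$. Choose $n\ge1$ such that the finitely many given elements are $n$-tame for both sequences. Put $G'=G_n$ and $f'=\sum_{1\le i<n}\lambda_if_i$ for steep $(\lambda_1,\dots,\lambda_{n-1})$. Put $\varepsilon=1/\lambda_0$ and $\rho(x)=c_x$. Assertion (1) follows from (b) and~\eqref{eq:mult}. Assertion (2) is (b) for elements of $R_1$.\qed

\section{From fields to the integers}

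We now prove Theorem~\ref{thm:int}. We keep the notation of the previous section, except that from now on $n=\lfloor d/2\rfloor-1$.

\subsection{Patching}

Let $\psi\in H^1(G,\R)$ be nonzero, with a height function $f$ on the cells of $\Hy^d$. Let $p$ be a prime and $s\ge0$. For an equivariant endomorphism $X$ of $C$ or $\widehat C$ in degrees $\le n$, put
\[
w_s(X)=\min\big(f(e')-f(e)+s\,v_p(b)\big).
\]
The minimum is taken over all cells $e$ and all nonzero terms $be'$ of $X(e)$. We have $w_s(XX')\ge w_s(X)+w_s(X')$.

\begin{defi}
A \emph{relation of slope $s$ at $p$} for $\psi$ consists of a nonzero integer $q$ and equivariant maps $h_i\colon C_i\to C_{i+1}$, for $0\le i\le n$, such that
\[
w_s(q-[h])>s\,v_p(q).
\]
\end{defi}

For $s=0$ the prime plays no role. If $X=q-[h]$, then $X$ commutes with $\partial$, and $X^r=q^r-[h']$ for some $h'$. Replacing $q$ by a power, we can therefore make the margin in the inequality as large as we like. So the choice of $f$ does not matter. Relations pass to finite index subgroups, and a given relation remains valid under small changes of $\psi$ and $s$. Finally, a relation in which $h$ has coefficients in the Novikov ring gives a true relation, by discarding the terms of large height.

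\begin{prop}\label{prop:patch}
Suppose that $\psi$ has a relation of slope $0$ with $q=q_0$. Suppose also that for each prime $p$ dividing $q_0$ there is $s_p>0$ with the following property: $\psi$ has relations at $p$ of all slopes in $[0,s_p]$, and one of slope $s_p$ has $q=1$. Then $\psi\in\Sigma^n(G,\Z)$.
\end{prop}

\pf We show by induction on $i\le n$ that $H_i(\widehat C)=0$. The complex $\widehat C$ is finitely generated and free over the Novikov ring. By exactness in lower degrees, there is a projection $\pi$ from $\widehat C_i$ onto the cycles. Write $\bar x\in H_i(\widehat C)$ for the class of $\pi x$. A relation with $X=q-[h]$ gives $q^r\bar x=\overline{X^r\pi x}$, and $w_s(\pi)\ge w_0(\pi)>-\infty$. Take $r$ large and rename $q^r$ as $q$. We obtain an operator $U$ with
\begin{equation}\label{eq:U}
q\bar x=\overline{Ux}\quad\text{for all }x,\qquad w_s(U)\ge s\,v_p(q)+1.
\end{equation}
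The inequality holds on any given compact set of slopes on which the relation is valid.

Fix a prime $p\mid q_0$. By compactness there are slopes $s_p=\sigma_1>\dots>\sigma_l=0$ and pairs $(q'_j,U_j)$, for $0\le j<l$, with the following properties. For $j\ge1$, the pair satisfies~\eqref{eq:U} at both $\sigma_j$ and $\sigma_{j+1}$. For $j=0$ it does so at $\sigma_1$, and $q'_0=1$. Choose $D$ with $w_0(U_j)\ge-D$ and $v_p(q'_j)\le D$ for all $j$.

Let $B\ge2D$ be large. Let $\kappa$ be the concave function on $[0,\infty)$ with $\kappa(0)=0$ that has slope $\sigma_j$ on $[(j-1)B,jB]$ for $j<l$ and is constant afterwards. It is bounded, and it is the minimum of affine functions $\kappa_j$ of slope $\sigma_j$, for $1\le j\le l$. For a chain $x$, let $\Phi(x)$ be the least value of $f(e)+\kappa(v_p(b))$ over its terms $be$.

Let $be$ be a term of $x$ and put $a=v_p(b)$. Choose $j\in\{0,\dots,l-1\}$ with $jB$ nearest to $a$. Then $b/q'_j\in\Z_{(p)}$. We claim that every term $b'e'$ of $(b/q'_j)U_je$ satisfies
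\[
f(e')+\kappa_\iota(v_p(b'))\ge f(e)+\kappa(a)+1\qquad(1\le\iota\le l).
\]
For $\iota\in\{j,j+1\}$ this follows from~\eqref{eq:U}. For other $\iota$, the point $a$ is at distance at least $B/2$ from the interval where $\kappa_\iota=\kappa$. So $\kappa_\iota(a)-\kappa(a)$ is at least a fixed positive multiple of $B$. Since $f(e')\ge f(e)-D$ and $v_p(b')\ge a-D$, the claim holds when $B$ is large.

Group the terms of $x$ according to $j$ and make these replacements. We get a chain $x'\in\widehat C_i$ with $m_p\bar x=\overline{x'}$ and $\Phi(x')\ge\Phi(x)+1$, where $m_p$ is a fixed integer prime to $p$. Now iterate, starting from a cell $e$. As $\kappa$ is bounded, some power of $m_p$ times $\bar e$ is represented by a chain supported at height at least $f(e)+1$.

By the relation of slope $0$, the same holds for a power of $q_0$ times $\bar e$. The integers $q_0$ and $m_p$, for $p\mid q_0$, have no common divisor. So it holds for $\bar e$ itself. Choosing these chains equivariantly gives an operator $V$ with $w_0(V)\ge1$ and $\overline{(1-V)x}=0$ for all $x$. Since $1-V$ is invertible on $\widehat C_i$, we conclude that $H_i(\widehat C)=0$.\qed

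\subsection{Cutting along a wall}

Intermediate slopes are dealt with by the next lemma. This is where we use that $n$ lies below the middle dimension of the walls.

\begin{lemma}\label{lem:cut}
Let $\varpi=p$, let $s>0$, and let $\psi\in\W(G)$ have kernel $K_0$. Put $A=G/K_0$. There are $c\ge0$ and matrices $h_i$ over $\Or_{K_0}*A$ such that every term $x_tt$ of every entry of $p^c-[h]$ satisfies
\[
s\,v(x_t)+\psi(t)>cs.
\]
\end{lemma}

\pf The kernel of the map $A\times\Z\to\R$ given by $(t,a)\mapsto\psi(t)+sa$ projects injectively to $\Z$. So it is trivial, or generated by a pair $(t_0,a_0)$ with $t_0$ nontrivial. Choose a wall $S$ with $\chi_S\ne0$, and in the second case with $\chi_S(t_0)\ne0$. Put $L=\ker\chi_S$ and $A'=L/K_0$. The map above is then injective on $A'\times\Z$.

Let $W$ be $M=\Hy^d/G$ cut along $S$. The fundamental groups of $S$ and $W$ lie in $L$. For any local coefficients there is an exact sequence
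\[
H_i(S)\to H_i(W)\to H_i(M)\to H_{i-1}(S).
\]
Since $n<\frac{d-1}2$, Corollary~\ref{cor:singer} shows that the homology of $S$ and of $M$ with coefficients in $\F_p((G))$ vanishes in degrees $\le n$. Hence so does that of $W$. By Lemma~\ref{lem:nak}, the homology of $S$ and of $W$ with coefficients in $D_L$ vanishes in degrees $\le n$. The same is then true with coefficients in the crossed product $D_L*(G/L)$, which is free over $D_L$. By the exact sequence, it is true for $M$ as well. So there is $h'$ over $D_L*(G/L)$ with $[h']=1$.

On $D_{K_0}*A$ put $w(\sum x_tt)=\min(s\,v(x_t)+\psi(t))$. On $D_{K_0}*A'$ the minimum is attained by a single term. So $w$ is a valuation there, and it extends to the ring of fractions $D_L$. Every nonzero element of $D_{K_0}*A'$ has the form $x_tt(1-u)$ with $w(u)>0$. The geometric series therefore shows that $D_{K_0}*A'$ is $w$-dense in $D_L$.

The valuation $w$ on $D_L$ is invariant under conjugation by $G$. Extend it to $D_L*(G/L)$ by $w(\sum x_\tau\tau)=\min(w(x_\tau)+\psi(\tau))$. This extension satisfies $w(xx')\ge w(x)+w(x')$, and $D_{K_0}*A$ is dense for it. Approximating $h'$, we get $h''$ over $D_{K_0}*A$ such that all entries of $1-[h'']$ have $w>0$. Take $h=p^ch''$ with $c$ large.\qed

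\subsection{End of the proof}

\noindent{\it Proof of Theorem~\ref{thm:int}.} Enlarge the wall system and shrink $G$ as in Lemma~\ref{lem:rfrs}. Let $\psi$ be the given class, or any wall class if none is given. We modify $(G,\psi)$ three times. Each time we first perturb $\psi$ in $\W(G)$ so that its kernel is $K_0$. We then apply Proposition~\ref{prop:exp}, and replace $G$ by $G'$ and $\psi$ by the class with height function $\psi+\varepsilon f'$.

All perturbations are taken so small that they preserve the condition $\pm\psi\in\Sigma^2$, if it was assumed. They also preserve the relations already found, on compact sets of slopes. We treat $\psi$ and $-\psi$ together, and describe the argument for $\psi$.

\emph{Slope zero.} Take $\varpi=0$. By Corollary~\ref{cor:singer} there is $h$ over $D_G$ with $[h]=1$. Apply Proposition~\ref{prop:exp} to its entries. Discard the terms of $\rho(h)$ of large height and clear denominators. This gives a relation of slope $0$. Let $q_0$ be its integer, which we may take to be the same for both signs.

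\emph{Large slopes.} For each $p\mid q_0$ take $\varpi=p$ and $M=1$. By Corollary~\ref{cor:singer} and Lemma~\ref{lem:nak} there is $h$ over $\Or_G$ with $[h]=1$. Apply Proposition~\ref{prop:exp}, truncate $\rho(h)$ and lift it to the integers. We get $\tilde h$ with $1-[\tilde h]=X+pX'$ and $w_0(X)>0$. This is a relation at $p$, with $q=1$, of some large slope $s_p$. The relation of slope $0$ is valid at $p$ for all slopes in some interval $[0,\delta]$.

\emph{Intermediate slopes.} Let $p\mid q_0$ and $s\in[\delta,s_p]$. Take $c$ and $h$ from Lemma~\ref{lem:cut}, and put $E=p^c-[h]$. There are $\eta>0$ and a compact neighbourhood $I\subset(0,\infty)$ of $s$ such that every term $x_tt$ of $E$ satisfies
\[
\sigma v(x_t)+\psi(t)\ge c\sigma+\eta\qquad(\sigma\in I).
\]
Let $\Theta\subset A$ consist of the identity and of all products, in either order, of an element occurring in $h$ and an element occurring in $\partial$. Choose $M$ with $\sigma M+\psi(t)\ge c\sigma+\eta$ for all $t\in\Theta$ and $\sigma\in I$. Let $X\subset\Or_{K_0}$ consist of the coefficients of $h$ and of the elements $u_t=p^{-v(x_t)}x_t$, for the terms $x_tt$ of $E$.

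Finitely many intervals $I$ cover $[\delta,s_p]$. Apply Proposition~\ref{prop:exp} to all the resulting triples $(p,M,X)$ at once. Lift the images under $\rho$ of the elements of $X$ to integer matrices with the same supports. This gives lifts $\tilde h$ of $\rho(h)$ and $\tilde E=\sum p^{v(x_t)}\tilde u_tt$ of $\rho(E)$, and $p^c-[\tilde h]-\tilde E$ is divisible by $p^M$.

By Proposition~\ref{prop:exp}(2), every term of this difference raises the new height by at least $\psi(t)-O(\varepsilon)$ for some $t\in\Theta$. Likewise $\tilde u_tt$ raises it by at least $\psi(t)-O(\varepsilon)$. Hence
\[
w_\sigma\big(p^c-[\tilde h]\big)\ge c\sigma+\eta-O(\varepsilon)>c\sigma\qquad(\sigma\in I)
\]
for small $\varepsilon$. So the new class has relations at $p$ of all slopes in $[0,s_p]$.

By Proposition~\ref{prop:patch}, we now have $\pm\psi\in\Sigma^n(G,\Z)$. Since the BNSR invariants are open, we may replace $\psi$ by a nearby rational class. A multiple of that class maps $G$ onto $\Z$. Its kernel is of type ${\rm FP}_n$, and it is finitely presented if we started with $\pm\psi\in\Sigma^2(G)$.\qed

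\end{document}
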